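\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem-plain}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\x}{\times}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}

\title[The Kodaira problem for $h^{2,0} = 1$ and for $\rho = 1$]{The Kodaira problem for K\"ahler manifolds with one holomorphic two-form or Picard number one}
\author{Claude}
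\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A compact K\"ahler manifold has projective deformations if $h^{2,0} = 0$, and also if its Picard number $\rho$ is zero. We show that both bounds are optimal, even up to bimeromorphic equivalence. There is a compact K\"ahler manifold with $h^{2,0} = 1$ and $b_2 = 8$, and another one with $\rho = 1$, none of whose smooth K\"ahler models is homotopy equivalent to a projective manifold. In every dimension $n \ge 4$ we also find a simply connected K\"ahler manifold with $h^{2,0} = 1$ whose rational cohomology ring is not that of a projective manifold.

The proofs rest on a linear form on Hodge classes which is non-negative on effective cycles and whose non-vanishing rules out polarizations. On the positive side, in an irreducible K\"ahler family with $h^{2,0} = 1$ the projective fibres are either absent or dense.
\end{abstract}

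\maketitle
\tableofcontents

\section{Introduction}

An \emph{algebraic approximation} of a compact K\"ahler manifold $X$ is a deformation having projective fibres arbitrarily close to $X$. The Kodaira problem asks whether one always exists. The answer is yes up to dimension three~\cite{Kod63, Gra18, Lin17}, and no in each higher dimension~\cite{Voi04}. Hacon and Wang~\cite{HW26} have recently proved Peternell's conjecture that minimal K\"ahler spaces can be approximated. What remains is to understand the manifolds that are not minimal, and in particular the uniruled ones.

Two conditions on $H^2(X)$ guarantee a positive answer in all dimensions. If $h^{2,0}(X) = 0$, then $X$ is projective by Kodaira's theorem. If the Picard number $\rho(X)$ is zero, then $c_1(X) = 0$ in real cohomology, and $X$ can again be approximated, see~\cite[Thm.~B]{BGL22}. It is natural to look at the next case.

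\begin{ques} \label{ques:main}
Let $X$ be a compact K\"ahler manifold with $h^{2,0}(X) = 1$, or with $\rho(X) = 1$. Does $X$, or at least some bimeromorphic model of $X$, deform to a projective manifold?
\end{ques}

\begin{rem-plain}[One equation]
If $h^{2,0} = 1$, a rational class close to a K\"ahler class has to satisfy a single equation in order to be of type $(1,1)$. Any variation of $H^{1,1}(X, \R)$ at all therefore produces projective fibres, see Section~\ref{sec:density}.
\end{rem-plain}

\subsection{Main results}

We answer Question~\ref{ques:main} in the negative for smooth K\"ahler models.

\begin{thm} \label{thm:bim}
There are compact K\"ahler manifolds $X_1$ and $X_2$, with
\[ \dim X_1 = 13, \quad h^{2,0}(X_1) = 1, \quad b_2(X_1) = 8 \qquad \text{and} \qquad \dim X_2 = 14, \quad \rho(X_2) = 1, \]
such that no compact K\"ahler manifold bimeromorphic to $X_1$ or to $X_2$ is homotopy equivalent to a projective manifold.
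\end{thm}

These manifolds are uniruled. If we do not insist on controlling all models, we can lower the dimension and also reach Kodaira dimension zero.

\begin{thm} \label{thm:small}
\leavevmode
\begin{enumerate}
\item For each $n \ge 4$ there is a simply connected compact K\"ahler $n$-fold with $h^{2,0} = 1$ whose rational cohomology ring is not isomorphic to that of any projective manifold. For $n = 4$ it is an iterated blowup of an irreducible holomorphic symplectic manifold.
\item There is a compact K\"ahler eightfold with $\rho = 1$ that is not homotopy equivalent to a projective manifold. It is the blowup of a flat K\"ahler manifold along a smooth connected surface.
\end{enumerate}
\end{thm}

\subsection{Corollaries}

Together with Kodaira's theorems and Lin's result on threefolds~\cite{Lin17}, Theorem~\ref{thm:small}(1) determines the exact range in which a bound on $h^{2,0}$ suffices.

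\begin{cor}[Sharp range]
Let $n \ge 1$ and $k \ge 0$ be integers. All compact K\"ahler $n$-folds with $h^{2,0} \le k$ admit algebraic approximations if and only if $n \le 3$ or $k = 0$.
\end{cor}

\subsection{Further results}

The following consequence of Green's density criterion describes what does hold when $h^{2,0} = 1$. No unobstructedness is needed.

\begin{thm}[All or nothing] \label{thm:density}
Consider a smooth proper family of compact K\"ahler manifolds with $h^{2,0} = 1$ over an irreducible complex space. Then the set of projective fibres is either empty or dense. In particular, projective fibres are dense in the Kuranishi space of any projective manifold with $h^{2,0} = 1$.
\end{thm}

\begin{rem-plain}[Scope]
Our results locate the boundary of the Kodaira problem. They fall short of a general description of the approximable manifolds. We do not know whether there is a counterexample with $h^{2,0} = \rho = 1$, or whether Theorem~\ref{thm:density} holds for all $h^{2,0}$. Nor do we decide whether every K\"ahler manifold has the Hodge numbers of a projective one.
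\end{rem-plain}

\subsection{Outline of proof of Theorem~\ref{thm:bim}}

We start from a non-algebraic two-dimensional torus $T$ with multiplication by a quartic field $K$. The group $G = S_3$ acts on $A = \ker(T^3 \to T)$, and the invariant part of $H^2(A)$ is $V = H^2(T)$. Dividing by $G$ thus leaves a single two-form.

\subsubsection*{Step 1: The defect}
A Hodge class in $H^4(A)$ gives a quadratic form on $V$. We attach to it a real number, its defect. Surfaces in $A$ have non-negative defect, and the defect is positive unless their slope is rational. A form of nonzero defect is incompatible with every polarizable Hodge structure on $V$ that preserves the intersection form and has $h^{2,0} \ne 0$.

\subsubsection*{Step 2: The construction}
We build a $G$-equivariant bundle $P \to A$ with fibre $(\P^1)^6$ in which no proper subvariety dominates $A$. The manifolds $X_1$ and $X_2$ are free quotients of products of $P$ with auxiliary manifolds.

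\subsubsection*{Step 3: Arbitrary models}
On any K\"ahler model of $P$, the eighth power of a relatively K\"ahler divisor class pushes forward to \emph{minus} an effective cycle on $A$. This cycle contains surfaces of irrational slope. Since all contributions have the same sign, the defect cannot cancel.

\subsection{Earlier work}

The approach to the Kodaira problem through minimal models began with Graf's paper~\cite{Gra18}, which is our starting point. It led to~\cite{Lin17, BGL22, HW26}.

The use of a number field to obstruct polarizations, and the way we recover Hodge substructures from a cohomology ring, are due to Voisin and Deligne~\cite{Voi04}. The torus $T$ is one of those used there. Oguiso's fourfolds~\cite{Ogu08}, studied further in~\cite{Wan21}, are bimeromorphic to products of two K3 surfaces and have $h^{2,0} = 2$. This is the smallest value we know of in the literature. Voisin's bimeromorphic counterexamples~\cite{Voi06} are fibred over products of Kummer varieties and have $h^{2,0} \ge 6$. See~\cite{GS20} for singular variants. From~\cite{Voi06} we take the idea of controlling models through a scarcity of subvarieties. The positivity of the defect is a relative of the Wirtinger inequality that Verbitsky uses to detect trianalytic subvarieties~\cite{Ver95}.

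\section{Notation and standard facts}

\subsection{Hodge structures}

Manifolds are connected. Cohomology has rational coefficients unless stated otherwise, and $\NS(X) \subset H^2(X)$ is the space of rational $(1,1)$-classes. We often omit pullback maps from the notation.

If $X$ is compact K\"ahler, let $z \in S^1$ act on $H^{p,q}(X)$ by $z^{p-q}$. This \emph{Hodge circle} acts on $H^*(X, \R)$ by ring automorphisms. A rational subspace is a Hodge substructure if and only if its real span is stable. On a stable real line the action is trivial.

We will assume repeatedly, for a contradiction, that $H^*(X)$ is also the cohomology ring of a projective manifold. It then carries a second Hodge structure, which is polarizable. We call it the \emph{new} structure and speak of the \emph{new circle}. The term ``Hodge class'' and the symbol $\NS$ always refer to the original structure.

\subsection{Results used} \label{sec:facts}

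Besides standard Hodge theory we need the following.

\begin{enumerate}
\item[(F1)] An irreducible subvariety of a complex torus, divided by the identity component of its stabilizer, lies in a translate of an abelian subvariety of the quotient torus~\cite[Thm.~10.9]{Uen75}.
\item[(F2)] A two-dimensional torus with $\NS = 0$ carries a vector bundle of rank two without coherent subsheaves of rank one~\cite{EF82}.
\item[(F3)] A stable bundle on a compact K\"ahler manifold has a Hermite--Einstein metric~\cite{UY86}. If the Einstein constant of such a metric is zero, all holomorphic sections are parallel. On a surface, a Hermite--Einstein bundle with $c_1 = 0$ has $c_2 \ge 0$, with equality only if it is flat~\cite[Chs.~III, IV]{Kob87}.
\item[(F4)] Each finite group acts freely on some smooth complete intersection of any given positive dimension~\cite{Ser58}. A projective manifold of dimension $2m$ contains a smooth complete intersection of $m$ very ample divisors whose cotangent bundle is ample~\cite{BD18}.
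\item[(F5)] If $p$ is a projective bimeromorphic morphism of manifolds and $F$ is a $p$-exceptional $\R$-divisor with $-F$ nef over the target, then $F$ is effective. This is the negativity lemma, cf.~\cite[Lemma~3.39]{KM98}.
\end{enumerate}

\section{A torus and its Hodge classes} \label{sec:torus}

Let $K = \Q(a)$, where $a^4 - a + 1 = 0$. This polynomial has no real root and is irreducible modulo $2$. Its resolvent cubic $y^3 - 4y - 1$ is irreducible and its discriminant is $229$. So the Galois group is $S_4$, and $\Q$ is the only proper subfield of $K$. Denote the complex embeddings of $K$ by $\sigma_1$, $\sigma_2$, $\sigma_3 = \bar\sigma_1$, $\sigma_4 = \bar\sigma_2$, and set
\[ T := \C^2 \big/ (\sigma_1, \sigma_2)\big(\Z[a]\big). \]
The group $K^\times$ acts on $H^1(T, \C)$ with characters $\sigma_1, \dots, \sigma_4$.

\begin{lem} \label{lem:torus}
\leavevmode
\begin{enumerate}
\item An element of $H^1(T)^{\otimes m}$ is a Hodge class if and only if $K^\times$ acts on it by a power of $\sigma_1 \sigma_2 \sigma_3 \sigma_4$. In particular there are no nonzero Hodge classes unless $4 \mid m$.
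\item Every torus isogenous to a power of $T$ has $\NS = 0$.
\item The subtori of $T^k$ correspond to the $K$-subspaces of $K^k$. Every irreducible subvariety of $T^k$ is a translate of a subtorus.
\end{enumerate}
\end{lem}

\begin{proof}
A rational tensor is a Hodge class if and only if each character $\prod \sigma_i^{n_i}$ occurring in it satisfies $n_1 + n_2 = n_3 + n_4$. The set of these characters is stable under $S_4$. Hence the condition means that all $n_i$ are equal. This gives~(1), and~(2) is the case $m = 2$.

A subtorus is a rational subspace of $K^k$ whose complexification is stable under the projector onto the eigenspaces of $\sigma_1$ and $\sigma_2$. It is then stable under the Galois conjugates of this projector, which generate the algebra $K \otimes \C$. So it is a $K$-subspace. All subquotients of $T^k$ are therefore isogenous to powers of $T$. By~(2) no nonzero one is an abelian variety, and~(F1) completes the proof of~(3).
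\end{proof}

\subsection{A cubic field}

Set $V := H^2(T)$ and $q(u, v) := \int_T uv$. There is an orthogonal decomposition $V_\R = V_1 \oplus V_2 \oplus V_3$ into real planes, whose complexifications are
\[ \langle dz_1 dz_2,\ d\bar z_1 d\bar z_2 \rangle, \qquad \langle dz_1 d\bar z_1,\ dz_2 d\bar z_2 \rangle, \qquad \langle dz_1 d\bar z_2,\ d\bar z_1 dz_2 \rangle. \]
The form $q$ has signature $(2,0)$ on $V_1$, $(1,1)$ on $V_2$ and $(0,2)$ on $V_3$.

Let $L \subset \End(V)$ be the space of self-adjoint endomorphisms $b$ such that $q(b\,\cdot, \cdot)$ is a Hodge class. By Lemma~\ref{lem:torus}(1), the space $L_\R$ consists of the endomorphisms acting on each $V_j$ by a real scalar $b_j$. The three planes correspond to the three partitions of $\{1,2,3,4\}$ into pairs, which $S_4$ permutes transitively. Hence $L$ is a cubic field. It is generated by any of its non-scalar elements.

\begin{prp}[No polarization] \label{prp:nopol}
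Let $V$ be given a polarizable Hodge structure of weight two whose circle preserves $q$ and commutes with $L$. Then this structure is purely of type $(1,1)$.
\end{prp}

\begin{proof}
Let $H$ be the smallest algebraic $\Q$-subgroup of $\mathrm{GL}(V)$ whose real points contain the circle. It is connected, preserves $q$ and commutes with $L$. Thus $H_\R \subset \prod_j \mathrm{SO}(V_j)$, and $H$ is commutative. It preserves a polarization and commutes with the Weil operator, so $H(\R)$ is compact. Since $V_2$ is hyperbolic, $H$ acts trivially on $V_2$.

Consequently $V^H$ is a nonzero $L$-subspace of $V$. Its real span then meets $V_1$ and $V_3$ nontrivially. A rotation of a definite plane that fixes a nonzero vector is the identity. So $H$ is trivial.
\end{proof}

\subsection{The defect}

Let $G = S_3$, let $\Lambda = \ker(\Z^3 \to \Z)$ be its standard lattice, and put
\[ A := T \otimes \Lambda = \big\{ (x_0, x_1, x_2) \in T^3 \;\big|\; x_0 + x_1 + x_2 = 0 \big\}. \]
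The representation $\Lambda_\Q$ is absolutely irreducible and orthogonal, and $H^1(A) \cong H^1(T) \otimes \Lambda_\Q$. Hence $u \mapsto \sum_i \pr_i^* u$ identifies $V$ with $H^2(A)^G$.

\begin{dfn}[Defect]
Let $\gamma \in H^4(A, \R)$ be a real combination of Hodge classes. Define $b(\gamma) \in L_\R$ by $\int_A \gamma u v = q\big(b(\gamma) u, v\big)$ for $u, v \in V$. The \emph{defect} of $\gamma$ is
\[ d(\gamma) := b(\gamma)_2 - b(\gamma)_1. \]
\end{dfn}

By Lemma~\ref{lem:torus}(3), an irreducible surface in $A$ is a translate of the subtorus given by a $K$-line in $\Lambda \otimes K$. We call it \emph{irrational} if that line is not defined over $\Q$.

\begin{prp}[Positivity of the defect] \label{prp:defect}
Every irreducible surface $S \subset A$ satisfies $d([S]) \ge 0$. If $S$ is irrational, then $d([S]) > 0$.
\end{prp}

\begin{proof}
Up to translation, $S$ is the image of an isogeny $x \mapsto (c_0 x, c_1 x, c_2 x)$ with $c_i \in \Z[a]$. Let $m$ be its degree. The class $u \in V$ pulls back to $\sum_i c_i^* u$. Evaluating on the bases of $V_2$ and $V_1$ given above, we find
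\[ m \cdot d([S]) = \Big( \sum_i |\sigma_1(c_i)|^2 \Big) \Big( \sum_i |\sigma_2(c_i)|^2 \Big) - \Big| \sum_i \sigma_1(c_i) \sigma_2(c_i) \Big|^2. \]
By Cauchy--Schwarz this is non-negative. If it vanishes, then $\sigma_1(c)$ and $\bar\sigma_2(c)$ are proportional. In that case all ratios of the $c_i$ lie in the proper subfield of $K$ on which $\sigma_1$ and $\bar\sigma_2$ agree, and so they are rational.
\end{proof}

We fix the homomorphism
\[ \pi\colon A \to T, \qquad \pi(x_0, x_1, x_2) = x_1 - a x_0. \]
Its kernel $S_0 \cong T$ is irrational. A transposition in $G$ has rational eigenlines, and a $3$-cycle has no eigenvalue in $K$. So the six $K$-lines belonging to the subtori $g S_0$, $g \in G$, are distinct. Subtori belonging to distinct $K$-lines are transversal.

\section{A simply connected fourfold} \label{sec:fourfold}

\subsection{The construction}

Let $M \to A/G$ be the generalized Kummer fourfold of $T$. By~\cite[\S\S7--9]{Bea83} it is a simply connected K\"ahler manifold with $h^{2,0} = 1$, and
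\[ U := H^2(M) = V \oplus \Q\delta, \]
where $\delta$ is the class of the exceptional divisor. This sum is orthogonal for the Beauville form $q_M$, which restricts to a positive multiple of $q$ on $V$. Moreover $\int_M x^4 = c\, q_M(x)^2$ for a constant $c > 0$. By Poincar\'e duality, a class $x \in U_\C$ satisfies $x^3 = 0$ if and only if $q_M(x) = 0$.

For general $t \in T$, let $W \subset M$ be the strict transform of the image of $\pi^{-1}(t)$.

\begin{lem} \label{lem:W}
The surface $W$ has finitely many singular points. At each of them it is a union of pairwise transversal smooth branches.
\end{lem}

\begin{proof}
Over the free locus of $G$ this holds because the surfaces $g\pi^{-1}(t)$ are pairwise transversal. The remaining points of $A$ are of the form $y \otimes w$, where $y \in T$ and $w$ is a permutation of $(1, 1, -2)$. We have $\pi(y \otimes w) = (w_1 - a w_0) y$, and the three numbers $w_1 - a w_0$ are distinct and nonzero. So for general $t$ the surface $\pi^{-1}(t)$ meets only finitely many non-free orbits, each in a single point, and avoids the finitely many points fixed by all of $G$.

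Near such a point there are linear coordinates $(z, y) \in \C^2 \x \C^2$ in which the stabilizer acts by $(z, y) \mapsto (z, \pm y)$. Being transversal to both eigenspaces, the surface is given by $z = \lambda(y)$ with $\lambda$ linear and invertible. A chart of $M$ has coordinates $(z, y_1^2, y_2/y_1)$. In it $W$ is parametrized by
\[ (y_1, m) \longmapsto \big( y_1 \lambda(1, m),\ y_1^2,\ m \big), \]
which is an embedding. The other chart is symmetric.
\end{proof}

Let $\widetilde M$ be the blowup of $M$ at the singular points of $W$, with exceptional classes $e_1, \dots, e_r$. The strict transform $\widetilde W$ is smooth and connected. Let $X$ be the blowup of $\widetilde M$ along $\widetilde W$, with exceptional class $e$. The manifold $X \x \P^{n-4}$ is K\"ahler and simply connected, and it has $h^{2,0} = 1$. We have
\[ H^2(X \x \P^{n-4}) = U \oplus N \oplus \Q h, \qquad N := \langle e_1, \dots, e_r, e \rangle, \]
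where $h$ is the hyperplane class. For $n = 4$, all terms involving $h$ are to be omitted.

Put $B(u, v) := \int_W uv$ for $u, v \in U$, and write $B = q_M(\tilde b\,\cdot, \cdot)$. Then $\tilde b$ is a self-adjoint Hodge endomorphism of $U$. So it preserves $\NS(M) = \Q\delta$ and $V$. Its restriction to $V$ is a nonzero rational multiple of $b([S_0])$. By Proposition~\ref{prp:defect} this restriction is not a scalar, hence it generates $L$.

\subsection{Proof of Theorem~\ref{thm:small}(1)}

Suppose that $H^*(X \x \P^{n-4})$ is isomorphic as a graded ring to the cohomology of a projective manifold.

\subsubsection*{Step 1: The new circle preserves $U$}

We show that the quadric cone $C = \{ q_M = 0 \} \subset U_\C$ is an irreducible component of $\{ x \in H^2_\C \mid x^3 = 0 \}$. As $B$ is not a multiple of $q_M$, there is $\alpha_0 \in C$ with $B(\alpha_0, \alpha_0) \ne 0$. In particular $\alpha_0^2 \ne 0$. Let
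\[ x = y + se + \tau h, \qquad y = \alpha + \sum t_i e_i, \qquad \alpha \in U_\C, \]
be a solution of $x^3 = 0$ close to $\alpha_0$. The coefficient of $h$ in $x^3$ is $3\tau (y + se)^2$, so $\tau = 0$. Next,
\[ 0 = \int_X (y + se)^3 e = s \Big( {-3} \int_{\widetilde W} y^2 + O(s) \Big) \]
gives $s = 0$. Finally $0 = \int_X y^3 e_i = -t_i^3$. Thus $x \in C$, as claimed. The new circle is connected and acts by ring automorphisms. It therefore preserves $C$, and also the span $U_\C$ of $C$.

\subsubsection*{Step 2: The new structure on $V$ is of type $(1,1)$}

We have $N = \{ x \in H^2 \mid x \cdot U^3 = 0 \}$, so $N$ is stable under the new circle. The line $U^4 = H^8(X)$ is stable, hence fixed pointwise. Thus the circle fixes $q_M^2$, and then also $q_M$.

The products $N \cdot N \cdot U \cdot U$ lie in $H^8(X)$. Since $e_i \cdot U = 0$ and $\int_X e^2 uv = -B(u, v)$, the bilinear forms on $U$ obtained in this way are the multiples of $B$. So the circle fixes $B$ and commutes with $\tilde b$. Now $V$ is the kernel of an irreducible cubic polynomial in $\tilde b$, because the eigenvalue on $\delta$ is rational. Hence $V$ is a substructure of the new Hodge structure. By Proposition~\ref{prp:nopol} it is of type $(1,1)$.

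\subsubsection*{Step 3: The Hodge--Riemann relations fail}

Let $\omega = \alpha + \beta + \tau h$ be a K\"ahler class of the projective manifold, where $\alpha \in V_\R$ and $\beta \in \NS(X)_\R = \R\delta \oplus N_\R$. Impose on $x \in \Sym^2 V_\R$ the following linear conditions:
\begin{enumerate}
\item[(a)] $\int_X x \alpha v = 0$ for all $v \in V$ (six conditions),
\item[(b)] $x$ is annihilated by all forms $q(b\,\cdot, \cdot)$ with $b \in L$ (three conditions).
\end{enumerate}
By Lemma~\ref{lem:torus}(1) there is no nonzero cubic Hodge form on $V$, so $V^3 \cdot \NS(X) = 0$. Also, the product of two classes in $\NS(X)$ defines one of the forms in~(b). It follows that $x(\alpha + \beta)$ is orthogonal to $H^2(X) = V \oplus \NS(X)$, hence zero. As $h^{n-3} = 0$, we get $x \omega^{n-3} = 0$. By Step~2, then, $x$ is a real primitive class of type $(2,2)$ for the new structure, and
\[ \int x^2 \omega^{n-4} = \tau^{n-4} \int_X x^2. \]
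To contradict the Hodge--Riemann relations it suffices to find solutions of~(a) and~(b) for which $\int_X x^2$ takes both signs.

Choose an orthogonal basis $v_1, \dots, v_6$ of $V_\R$ with $q(v_i, v_i) = \eps_i = \pm 1$. Each sign occurs three times. Up to a common positive factor,
\[ \int_X v_i^2 v_j^2 = \eps_i \eps_j + 2\delta_{ij}, \]
and all other quartic monomials integrate to zero. So the form $\int_X x^2$ is positive definite on the span of the twelve monomials $v_i v_j$ with $\eps_i = \eps_j$, and that span contains a nonzero solution. The form is negative definite on the span of the nine monomials with $\eps_i \ne \eps_j$. There condition~(b) holds automatically for $b = 1$. Only eight conditions remain, and again there is a nonzero solution. \qed

\section{An obstruction on \'etale covers} \label{sec:criterion}

In this section $A'$ is a power of $T$, possibly a point. It is equipped with an affine $G$-action such that $H^1(A')$ contains no copy of $\Lambda_\Q$. We denote by $\eta \in H^*(A')$ the class of a point.

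\begin{prp}[Criterion for non-projectivity] \label{prp:criterion}
Let $X$ be a compact K\"ahler $n$-fold, and let $\widetilde X \to X$ be a connected \'etale Galois cover with group $G$. Put $N := \NS(\widet X)$. Let $f\colon \widetilde X \to A \x A'$ be an equivariant surjective holomorphic map. Assume that:
\begin{enumerate}
\item $H^1(\widetilde X) = H^1(A \x A')$ and $H^2(\widetilde X) = H^2(A \x A') \oplus N$.
\item The real algebra generated by $N$ and $\eta$ contains a class $\gamma$ of degree $2n - 4$ such that the form $(u, v) \mapsto \int_{\widetilde X} \gamma u v$ on $V$ is not a multiple of $q$.
\end{enumerate}
Then $X$ is not homotopy equivalent to a projective manifold.
\end{prp}

\begin{proof}
Suppose it is. Lifting the equivalence to the covers, we get a new, polarizable Hodge structure on the ring $H^*(\widetilde X)$ whose circle commutes with $G$.

\subsubsection*{Step 1: The torus part}
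The subspaces $H^1(A)$ and $H^1(A')$ are sums of isotypic components, so they are stable under the new circle. Hence $\eta$ is fixed. The space $H^1(T) = \Hom_G\big(\Lambda_\Q, H^1(A)\big)$ inherits a Hodge structure of weight one. Therefore $V = \bigwedge^2 H^1(T)$ is a polarizable substructure with $h^{2,0} = 1$, and $q$ is fixed.

\subsubsection*{Step 2: The new circle preserves $N$}
Let $m = \dim(A \x A')$ and $r = n - m$. Since $\NS(A \x A') = 0$, we have $f_*(D^{r+1}) = 0$ for all $D \in N_\R$. In other words,
\begin{equation} \label{eqn:complement}
D^{r+1} \cdot H^{2m-2}(A \x A') = 0.
\end{equation}
We claim that $N_\R$ is the only complement of $H^2(A \x A', \R)$ all of whose elements satisfy~\eqref{eqn:complement}. Any other one is the graph of a linear map $\lambda\colon N_\R \to H^2(A \x A', \R)$. For $w \in H^{2m-2}(A \x A')$ we then get
\[ 0 = \int_{\widetilde X} \big(D + \lambda(D)\big)^{r+1} w = (r + 1)\, f_*(D^r) \int_{A \x A'} \lambda(D)\, w. \]
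The polynomial $D \mapsto f_*(D^r) \in \R$ is not zero, being positive on the $N$-component of a K\"ahler class. So $\lambda = 0$. By this uniqueness, $N_\R$ is stable.

\subsubsection*{Step 3: Conclusion}
The algebra generated by $N$ and $\eta$ is now stable, and it consists of Hodge classes. Its part of degree $2n - 4$ thus defines, via $q$, a subspace of $L_\R \subset \End(V_\R)$ that is stable under conjugation by the new circle. This subspace is rational, and by~(2) it contains a non-scalar element of $L$. So it generates $L_\R \cong \R^3$ as an algebra. This algebra has a finite automorphism group, hence the new circle commutes with $L$. Proposition~\ref{prp:nopol} now contradicts Step~1.
\end{proof}

\subsection{Two auxiliary manifolds} \label{sec:aux}

We will use two pairs $(A', Y)$ such that $G$ acts freely on $A' \x Y$. In both, $A' \x Y$ contains no rational curves.

\subsubsection*{Case I}
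Here $A'$ is a point. By~(F4), let $G$ act freely on a six-dimensional smooth complete intersection. In the quotient choose a three-dimensional complete intersection with ample cotangent bundle, and let $Y$ be its preimage. By the Lefschetz theorem, $Y$ is simply connected and $H^2(Y) = \Q h$ with $h$ ample. Its cotangent bundle is ample, so it has no rational curves.

\subsubsection*{Case II}
Here $Y$ is a point and $A' = T \x T$. Choose points $\tau_2, \tau_3 \in T$ of orders $2$ and $3$. Let $G$ act on the first factor as the group of maps $x \mapsto \pm x + k\tau_3$. On the second factor, let odd permutations translate by $\tau_2$ and even ones act trivially. Every element $g \ne 1$ is a nontrivial translation on one of the two factors. Only the trivial and the sign representation occur in $H^1(A')$.

\section{A bundle without horizontal subvarieties} \label{sec:bundle}

Let $E$ be a bundle on $T$ as in~(F2). Since $\NS(T) = 0$, we may twist $E$ so that its determinant is trivial. It is stable for every K\"ahler metric. Flat unitary bundles on a torus split, so~(F3) gives $c_2(E) > 0$. For $g \in G$ put
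\[ \pi_g := \pi \circ g^{-1}\colon A \to T, \qquad E_g := \pi_g^* E. \]
The class $c_2(E_g)$ is a positive multiple of $[g S_0]$. By Proposition~\ref{prp:defect} it has positive defect.

Let $\varphi\colon P \to A$ be the fibre product of the six bundles $\P(E_g)$. It is a K\"ahler manifold of dimension $10$. The $G$-action on $A$ lifts to $P$, permuting the factors transitively. If $\xi_g$ are the tautological classes, then
\[ H^2(P) = H^2(A) \oplus \NS(P), \qquad \NS(P) = \bigoplus_{g \in G} \Q \xi_g, \qquad \xi_g^2 = -c_2(E_g). \]

\begin{lem} \label{lem:horizontal}
No proper closed analytic subset of $P$ maps onto $A$.
\end{lem}

\begin{proof}
Suppose there is one. Choose a minimal set of factors such that its image in their fibre product is still a proper subset. This image surjects onto the product with one factor fewer. Hence it contains a divisor dominating $A$. We obtain a nonzero section
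\[ s \in H^0\Big( A,\ \mathcal L \otimes \bigotimes_{g} \Sym^{m_g} E_g \Big), \]
where $\mathcal L$ is a line bundle and the $m_g \ge 0$ are not all zero. As $\NS(A) = 0$, the bundle $\mathcal L$ is flat unitary.

Fix a flat K\"ahler metric on $A$. For each $g$, give $T$ the quotient metric along $\pi_g$, and pull back the corresponding Hermite--Einstein $\mathrm{SU}(2)$-connection of $E$. The resulting connection on $E_g$ is Hermite--Einstein with constant zero. By~(F3), the section $s$ is parallel. It is enough to show that the holonomy algebra $\mathfrak h$ of $\bigoplus E_g$ is all of $\bigoplus_g \mathfrak{su}(2)$, because $\bigotimes \Sym^{m_g} \C^2$ has no nonzero vector invariant under this algebra.

Each of the connections on $E$ has holonomy algebra $\mathfrak{su}(2)$. Indeed, it is not flat. If the algebra were one-dimensional, $E$ would split into line bundles on an \'etale cover of degree at most two, and $c_2(E)$ would vanish by Lemma~\ref{lem:torus}(2). For $g \ne g'$ the map $(\pi_g, \pi_{g'})\colon A \to T \x T$ is an isogeny. So $\mathfrak h$ surjects onto the sum of any two summands.

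Now fix $g$. For each $g' \ne g$ there are elements of $\mathfrak h$ with arbitrary $g$-component and vanishing $g'$-component. An iterated bracket of five such elements, one for each $g'$, lies in the summand of $g$. As $\mathfrak{su}(2)$ is perfect, these brackets span that summand.
\end{proof}

\begin{prp}[The defect survives on every model] \label{prp:survive}
Let $P'$ be a compact K\"ahler manifold with a holomorphic map $\varphi'\colon P' \to A$, and assume that $P'$ is bimeromorphic to $P$ over $A$. Let $D \in \NS(P')_\R$ be such that $D + \varphi'^* \alpha$ is a K\"ahler class for some $\alpha \in H^2(A, \R)$. Then
\[ d\big( \varphi'_*(D^8) \big) < 0. \]
\end{prp}

\begin{proof}
Resolve $P \dashrightarrow P'$ by a sequence of blowups with smooth centres $p\colon Z \to P$. Let $p'\colon Z \to P'$ and $\psi\colon Z \to A$ be the induced maps. Write
\[ p'^* D = p^* D_0 - F, \qquad D_0 = \sum_g m_g \xi_g, \]
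where $F$ is a $p$-exceptional $\R$-divisor. The class $p'^* D$ is nef on the fibres of $\psi$, hence on those of $p$. By~(F5), $F$ is effective.

By Lemma~\ref{lem:horizontal}, the map $p$ is an isomorphism over a dense open subset of $A$. On a general fibre $(\P^1)^6$ of $\varphi$, the class $D_0$ is therefore the pullback of a K\"ahler class by a bimeromorphic morphism. So all $m_g$ are positive. By Lemma~\ref{lem:torus}(3), each component $F_j$ of $F$ maps onto a point or onto a surface $S_j \subset A$.

Consider the identity
\[ (p'^* D)^8 = (p^* D_0)^8 - F \cdot \sum_{i=0}^{7} (p^* D_0)^i (p'^* D)^{7-i} \]
and push it forward to $H^4(A, \R)$. Components of $F$ that map to points contribute nothing. If $\psi(F_j) = S_j$, then $F_j \cdot (p^* D_0)^i (p'^* D)^{7-i}$ pushes forward to a multiple of $[S_j]$. The coefficient is an intersection number of nef classes on a general fibre of $F_j \to S_j$, so it is non-negative. Hence
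\[ \varphi'_*(D^8) = \varphi_*(D_0^8) - \sum_j \mu_j [S_j], \qquad \mu_j \ge 0. \]
A monomial in the $\xi_g$ has nonzero push-forward only if all six exponents are odd. In degree eight this gives
\[ \varphi_*(D_0^8) = - \frac{8!}{3!} \Big( \prod_g m_g \Big) \sum_g m_g^2\, c_2(E_g). \]
The classes $c_2(E_g)$ have positive defect, and the $[S_j]$ have non-negative defect by Proposition~\ref{prp:defect}. The assertion follows.
\end{proof}

\section{Proof of main results}

Theorem~\ref{thm:small}(1) was proved in Section~\ref{sec:fourfold}.

\subsection{Proof of Theorem~\ref{thm:bim}}

For $(A', Y)$ as in Section~\ref{sec:aux}, set
\[ \widetilde X := P \x A' \x Y, \qquad X := \widetilde X / G. \]
The action is free, so $X$ is a compact K\"ahler manifold. We call it $X_1$ in Case~I and $X_2$ in Case~II. Their dimensions are $13$ and $14$. We have
\begin{equation} \label{eqn:H2}
H^2(\widetilde X) = H^2(A \x A') \oplus \NS(P) \oplus H^2(Y),
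\end{equation}
and the last two summands make up $\NS(\widetilde X)$. Taking invariants gives
\[ H^2(X_1) = V \oplus \Q \sum\nolimits_g \xi_g \oplus \Q h, \qquad \NS(X_2) = \Q \sum\nolimits_g \xi_g. \]
Thus $h^{2,0}(X_1) = 1$, $b_2(X_1) = 8$ and $\rho(X_2) = 1$.

Let $X'$ be a compact K\"ahler manifold bimeromorphic to $X$. It has the same fundamental group, hence an \'etale $G$-cover $\widetilde X'$ that is equivariantly bimeromorphic to $\widetilde X$. The induced map $\widetilde X' \dashrightarrow A \x A' \x Y$ is holomorphic, since the target has no rational curves. We check the two assumptions of Proposition~\ref{prp:criterion}.

The first cohomology group is a bimeromorphic invariant. Pull back~\eqref{eqn:H2} to a common resolution and push it forward to $\widetilde X'$. This shows that $H^2(\widetilde X')$ is spanned by $H^2(A \x A')$ and $\NS(\widetilde X')$. The sum is direct because $\NS(A \x A') = 0$. So assumption~(1) holds.

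Let $D \in \NS(\widetilde X')_\R$ be the second component of a K\"ahler class, and put
\[ \gamma := \eta \cdot h^{\dim Y} \cdot D^8. \]
A general fibre $P'$ of $\widetilde X' \to A' \x Y$ is a K\"ahler manifold, bimeromorphic to $P$ over $A$. Its class is a positive multiple of $\eta \cdot h^{\dim Y}$. Hence the form defined by $\gamma$ on $V$ is a positive multiple of the one defined by $\varphi'_*(D^8|_{P'})$, where $\varphi'\colon P' \to A$ is the projection. By Proposition~\ref{prp:survive} this form has nonzero defect, so it is not a multiple of $q$. This is assumption~(2). \qed

\subsection{Proof of Theorem~\ref{thm:small}(2)}

Take $A'$ as in Case~II and fix $y \in A'$. The six translates of $S_0 \x \{y\}$ under $G$ are disjoint, because $G$ acts freely on $A'$. Let $\widetilde X$ be the blowup of $A \x A'$ along their union. Then $X = \widetilde X / G$ is the blowup of the flat eightfold $(A \x A')/G$ along a smooth connected surface. The space $\NS(\widetilde X)$ is spanned by the six exceptional classes, so $\rho(X) = 1$. If $e$ is the exceptional class over $S_0 \x \{y\}$, then
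\[ \int_{\widetilde X} e^6 u v = - \int_{S_0} u v \qquad \text{for } u, v \in V. \]
By Proposition~\ref{prp:defect} this form is not a multiple of $q$. Proposition~\ref{prp:criterion} applies. \qed

\section{Density of projective fibres} \label{sec:density}

\subsection{Proof of Theorem~\ref{thm:density}}

Passing to the universal cover of a resolution, we may assume that the base $S$ is a simply connected manifold. The Gauss--Manin connection induces a holomorphic map of vector bundles
\[ \overline\nabla\colon T_S \otimes \mathcal H^{1,1} \longrightarrow \mathcal H^{0,2}, \]
whose target has rank one.

Suppose that $\overline\nabla \ne 0$. Then it is nonzero at every point $s$ of a dense open set. K\"ahler classes span $H^{1,1}(X_s)$, so $\overline\nabla(\,\cdot \otimes \omega)$ is surjective for some K\"ahler class $\omega$ on $X_s$. Green's criterion~\cite[Prop.~5.20]{Voi03} says that in this situation $\omega$ is a limit of rational $(1,1)$-classes on fibres tending to $X_s$. These classes are eventually K\"ahler. Hence the projective fibres are dense.

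Suppose instead that $\overline\nabla = 0$. Then $F^1 H^2$ is flat, and so is its real part $H^{1,1}(X_s, \R)$. If some fibre is projective, an ample class on it stays of type $(1,1)$ over all of $S$, and is K\"ahler over a nonempty open set. By~\cite[Thm.~0.9]{DP04}, the K\"ahler cones are invariant under parallel transport outside a countable union of proper analytic subsets. So this rational class is K\"ahler on a dense set of fibres.

For the last assertion, apply the first one to each irreducible component of the Kuranishi space through the origin. \qed

\end{document}
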